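\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\usepackage[top=3cm, bottom=3cm, left=2.5cm, right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The scaling limit at an inflection point of the flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
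\maketitle

\begin{abstract}
We find the equilibrium scaling limit of the one-dimensional stochastic
conservation law with cubic flux, at any fixed coupling. At the inflection
point the limit is Gaussian and the diffusivity is asymptotic to an explicit
multiple of $\sqrt{\log t}$. In a window of densities around that point the
limit is the stochastic Burgers equation, although the asymmetry is not weak.
\end{abstract}

\section{Introduction}

The subject of this paper is the conservation law
\begin{equation}\label{eq:model}
  \partial_t v=\nu\partial_x^2v+\lambda\partial_x\Pi(v^3)
  +\sqrt{2\nu}\,\partial_x\Pi\xi,\qquad v_0=\rho+\Pi\eta,
\end{equation}
on the large torus $\R/(2\pi h^{-1}\Z)$, $h^{-1}\in\mathbb N$. The constants
$\nu>0$ and $\lambda\neq0$ are fixed, $\xi$ is a space-time white noise,
$\eta$ is an independent space white noise, and $\Pi$ keeps the Fourier modes
$0<|k|\le1$. At a density $\rho\ne0$ the flux is curved and one expects KPZ
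fluctuations. At the inflection point $\rho=0$ the quadratic term is absent
and the cubic term is marginal. Derrida, Lebowitz, Speer and
Spohn~\cite{DLSS} met this situation in their study of the Toom interface.
Mode coupling and renormalization group computations~\cite{DS,PBMH} predict
Gaussian fluctuations with a diffusivity that diverges like $\sqrt{\log t}$.
The best published bounds that we know of are due to Quastel and
Valk\'o~\cite{QV}: for lattice gases at an inflection point the diffusivity
lies between $\log\log t$ and $\log t$, in the sense of Laplace transforms. To
our knowledge no scaling limit has been obtained for a model of this class.

We prove the prediction for~\eqref{eq:model}, and we show how KPZ behavior
sets in when $\rho$ moves away from $0$. For small $\eps>0$ let
\[
  c_*=|\lambda|\Big(\frac{2\sqrt3}{\pi}\Big)^{1/2},\qquad
  D_\eps=c_*\sqrt{\log(1/\eps)},\qquad \tau=\frac1{\eps^2D_\eps},\qquad
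  c(\rho)=3\lambda\Big(\rho^2+\frac1\pi\Big).
\]

\begin{theorem}\label{thm:main}
Let $h$ and $\rho$ depend on $\eps$ in such a way that, as $\eps\to0$,
\[
  h/\eps\to0,\qquad b_\eps:=\frac{3\lambda\rho}{\eps^{1/2}D_\eps}\to b\in\R .
\]
Then $u^\eps_t(x)=\eps^{-1/2}\big(v_{\tau t}(x/\eps-c(\rho)\tau t)-\rho\big)$
converges in law in $C(\R_+,\cS'(\R))$ to the stationary energy solution of
\begin{equation}\label{eq:SBE}
  \partial_tu=\partial_x^2u+b\,\partial_xu^2+\sqrt2\,\partial_x\xi .
\end{equation}
In particular, for $\rho=0$ the limit is the stationary Ornstein--Uhlenbeck
process.
\end{theorem}

\begin{theorem}\label{thm:GK}
Let $\rho=0$ and define the diffusivity by the Green--Kubo formula
\[
  \mathcal D(t)=\nu+\frac{\lambda^2}{2t}\,\frac h{2\pi}\,
  \E\Big[\Big(\int_0^t\!\int_0^{2\pi/h}v_s(x)^3\,\dd x\,\dd s\Big)^2\Big].
\]
Then $\mathcal D(t)\sim|\lambda|\,(\sqrt3\,\pi^{-1}\log t)^{1/2}$ as
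$t\to\infty$, uniformly in $h\le1/t$.
\end{theorem}

Neither limit depends on $\nu$. The viscosity and the noise
in~\eqref{eq:SBE} are produced entirely by the cubic term.

Our starting point is the proof by Gubinelli and Perkowski~\cite{GP16} of the
Hairer--Quastel theorem~\cite{HQ} for weakly asymmetric equations. They solve
a Poisson equation by chaos expansion and add a forward and a backward
martingale, so that the antisymmetric drift cancels. This ``It\^o trick''
gives a Boltzmann--Gibbs principle, which identifies the limit as an energy
solution~\cite{GJ14,GJ13,GP18}. At fixed $\lambda$ the trick loses a factor
$D_\eps$, because it only sees the bare viscosity. We recover this factor by
adding one corrector to the test function in the forward martingale and a
different one in the backward martingale (Proposition~\ref{prop:ito}).

\begin{remark}
The closest results concern dimension two. Cannizzaro, Moulard and
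Toninelli~\cite{CMT} proved a Gaussian limit with diffusivity $(\log t)^{2/3}$
for the Burgers equation. This was extended to other nonlinearities
in~\cite{CKM} and to the exclusion process, with tightness, in~\cite{Mou}. For
the anisotropic KPZ equation, \cite{CET} gives the order $\sqrt{\log t}$ up to
$\log\log t$ factors. These papers work with explicit approximations of the
resolvent. Our correctors are not explicit: we show that they are localized in
frequency, and use those of one scale to analyze the next. Scale by scale
homogenization was developed for diffusions in critical random drifts
in~\cite{CMOW,ABK}. We also borrow the fluctuation--dissipation decomposition
of~\cite{LY} and the method of slowly varying weights of~\cite{CT,SVY}.
\end{remark}

\begin{remark}
Any polynomial flux of degree three reduces to~\eqref{eq:model} by a shift of
$v$ and a change of frame. We do not treat other fluxes, since the degree is
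used in Lemma~\ref{lem:comm}. As in~\cite{GP16}, we need the equilibrium
initial condition and a regularization with an explicit invariant measure.
\end{remark}

\paragraph{Notation}
Let $\Lambda=\{k\in h\Z:0<|k|\le1\}$, and let $u_k$ be the coefficient of $u$
along $(h/2\pi)^{1/2}e^{ikx}$. For $\ell\in\Lambda^p$ we write
$[\ell]=\sum_a\ell_a$ and $|\ell|^2=\sum_a\ell_a^2$. The law of $\Pi\eta$ is
$\mu$. The norm and inner product of $L^2(\mu;\mathbb C)$ are $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$, the latter antilinear in its first argument. A
polynomial in $(u_k)_{k\in\Lambda}$ \emph{has modes $\le r$} if it depends only
on the $u_k$ with $|k|\le r$. Implicit constants never depend on $h$.

\section{Preliminaries}

\paragraph{Moving frame}
Under $\mu$ the variance of $u(x)$ is $1/\pi$, so in terms of Wick powers
\[
  (\rho+u)^3={:}u^3{:}+3\rho\,{:}u^2{:}+3(\rho^2+\pi^{-1})u+\text{const}.
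\]
The substitution $u_t(x)=v_t(x-c(\rho)t)-\rho$ removes the linear term and
preserves the law of the noise. Thus $u$ solves a finite-dimensional SDE with
generator
\[
  \cL=L+\rho B,\qquad L=-\nu S+A.
\]
Here $-\nu S$ is the Ornstein--Uhlenbeck part, and $A$ and $B$ are the
derivatives along the vector fields $\lambda\partial_x\Pi\,{:}u^3{:}$ and
$3\lambda\partial_x\Pi\,{:}u^2{:}$.

\paragraph{Invariant measure}
Both vector fields are divergence free and conserve $\int u^2$. Hence there is
no blow-up, $\mu$ is invariant, and the time-reversed process has the generator
$\hat\cL=-\nu S-A-\rho B$; see~\cite[Section~2]{GP16}. In other words, time
reversal changes the sign of $\lambda$. For a polynomial $F$, the Dynkin
martingale $F(u_t)-F(u_0)-\int_0^t\cL F(u_s)\dd s$ has variance
$2\nu t\langle F,SF\rangle$.

\paragraph{Chaos expansion}
Let $a_k=\partial/\partial u_k$, with adjoint $a_k^*=u_k-a_{-k}$, and put
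$a_\ell=a_{\ell_1}\cdots a_{\ell_p}$. A \emph{configuration} $\omega$ is a
finite multiset of elements of $\Lambda$, which we call particles, and
$|\omega|$ is their number. After normalization, the Wick monomials
$\prod_{k\in\omega}a_k^*1$ form an orthonormal basis of $L^2(\mu)$. We write
$F(\omega)$ for the coefficients of $F$ in this basis. The operator
$S=\sum_kk^2a_k^*a_k$ is diagonal, with eigenvalues
$E(\omega)=\sum_{k\in\omega}k^2$. We set
\[
  \|F\|_{\pm1,\kappa}=\|(\kappa^2+S)^{\pm1/2}F\|,\qquad
  \|F\|_{\pm1}=\|F\|_{\pm1,0}.
\]
On configurations with $E\ge\kappa^2$ the two versions are equivalent.

Multiplication by a Wick monomial is the normally ordered product of the
operators $a_k^*+a_{-k}$. Expanding, and symmetrizing over the annihilated
particles, we get
\begin{equation}\label{eq:AB}
  A=\gamma\big(W_{13}+\tfrac32W_{22}+W_{31}\big),\qquad
  B=\frac{3\lambda}{\sqrt{2\pi}}(W_{12}+W_{21}),\qquad
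  \gamma=\frac\lambda{2\pi},
\end{equation}
where
\[
  W_{pq}=h^{(p+q-2)/2}\sum_{\ell\in\Lambda^p,\ m\in\Lambda^q,\ [\ell]=[m]}
  \mathrm i\,[\ell]\,a_m^*a_\ell=-W_{qp}^* .
\]
The entries of $\ell$ and $m$ are the \emph{legs} of the term $a_m^*a_\ell$.
Note that $A$ preserves the total momentum $\sum_{k\in\omega}k$ and the parity
of $|\omega|$. The Fourier coefficients of the current are
\[
  J_k=\gamma h\sum_{\ell\in\Lambda^3,\ [\ell]=k}a_\ell^*1,\qquad k\in h\Z .
\]
With this notation
$\mathcal D(t)=\nu+(2t)^{-1}\E[(\int_0^tJ_0(u_s)\dd s)^2]$.

\section{Boltzmann--Gibbs principle}

We show that on functions of the slow modes the cubic term acts like an
additional viscosity, up to a corrector. We then compute this viscosity and use
it to estimate time integrals.

\subsection{First estimates}

For $\kappa\ge0$ and $\mathcal T\subset\Lambda^p$, $p\le3$, define
\[
  \Theta_p(\mathcal T)=\sup_k\,|k|^{3-p}h^{p-1}
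  \sum_{\ell\in\mathcal T,\,[\ell]=k}\frac1{\kappa^2+|\ell|^2},\qquad
  \cE_p(F,\omega)=\sum_{\ell\in\Lambda^p}(\kappa^2+|\ell|^2)
  |a_\ell F(\omega)|^2 .
\]
Let $p+q=4$. The Cauchy--Schwarz inequality, first at fixed $k=[\ell]$ and then
in $k$, gives
\begin{equation}\label{eq:CS}
  h\sum_{\substack{\ell\in\mathcal T,\ m\in\mathcal T'\\ [\ell]=[m]}}
  |[\ell]|\,|a_\ell F(\omega)|\,|a_mG(\omega)|
  \le\big(\Theta_p(\mathcal T)\,\Theta_q(\mathcal T')\,
  \cE_p(F,\omega)\,\cE_q(G,\omega)\big)^{1/2}.
\end{equation}
For any function $\Phi$ we also have
\begin{equation}\label{eq:count}
  \sum_{\omega}\sum_{\ell\in\Lambda^p}\Phi(\omega,\ell)|a_\ell F(\omega)|^2
  =\sum_{\omega'}|F(\omega')|^2\sum_{\ell\subset\omega'}\Phi(\omega'-\ell,\ell),
\end{equation}
where the last sum runs over the ordered choices of $p$ distinct particles of
$\omega'$. In particular
$\sum_\omega\cE_p(F,\omega)\lesssim n^p\|F\|_{1,\kappa}^2$ if $F$ has degree at
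most $n$.

Since $0\notin\Lambda$, the sums in $\Theta_p$ are bounded by the corresponding
integrals, which yields
\begin{equation}\label{eq:Theta}
\begin{aligned}
  &\Theta_1,\Theta_2\lesssim1,\qquad
  \Theta_3(\mathcal T)\lesssim\log(e+r/\kappa)
  \quad\text{if }\mathcal T\subset[-r,r]^3,\\
  &\Theta_p(\mathcal T)\lesssim\delta/\kappa\quad
  \text{if every $\ell\in\mathcal T$ has an entry in $[-\delta,\delta]$, where
  $\delta\le\kappa$.}
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:basic}
Let $F,G$ be polynomials of degree at most $n$, and let
$0<\delta\le\kappa\le1$.
\begin{itemize}
\item[i)] If $F$ and $G$ have modes $\le r$, then
$|\langle G,AF\rangle|\lesssim
n^2\log^{1/2}(e+r/\kappa)\|F\|_{1,\kappa}\|G\|_{1,\kappa}$.
\item[ii)] If $A^\delta$ is the sum of the terms of $A$ with a leg in
$[-\delta,\delta]$, then
\[
  |\langle G,A^\delta F\rangle|\lesssim n^2(\delta/\kappa)^{1/2}
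  \log^{1/2}(e/\kappa)\|F\|_{1,\kappa}\|G\|_{1,\kappa}.
\]
\item[iii)] $\|BF\|_{-1}\lesssim n^2\kappa^{-1/2}\|F\|_{1,\kappa}$.
\end{itemize}
\end{lemma}

\begin{proof}
For i) and ii), sum~\eqref{eq:CS} over $\omega$ and use~\eqref{eq:Theta}. The
same argument, with $\kappa=0$ on the side of $G$, gives
\begin{align*}
  |\langle G,W_{12}F\rangle|^2&\lesssim n^2\|G\|_1^2\sum_k|k|\|a_kF\|^2
  \le n^3\kappa^{-1}\|G\|_1^2\|F\|_{1,\kappa}^2,\\
  |\langle G,W_{21}F\rangle|^2&\lesssim
  n^2\|G\|_1^2\|F\|^2_{1,\kappa}\;h\sum_{k\in\Lambda}(\kappa^2+k^2)^{-1}
  \lesssim n^2\kappa^{-1}\|G\|_1^2\|F\|_{1,\kappa}^2 ,
\end{align*}
and iii) follows by duality.
\end{proof}

\subsection{Correctors}

We use the scales
\[
  \kappa_j=e^{-j^3},\qquad n_j=\exp(j^{7/4}),\qquad
  \kappa_j'=\kappa_j(2n_j)^{-4}.
\]
The integer $j$ is always large and such that $h\le\kappa_{j+1}$. A quantity is
\emph{negligible}, written $O(j^{-\infty})$, if it is $O(j^{-p})$ for every
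$p$. For instance $n_j^C(\kappa_{j+1}/\kappa_j')^{1/2}$ is negligible for every
$C$. In this subsection and the next, unless we say otherwise, constants depend
on $\nu$ only through a lower bound $\nu\ge\nu_0>0$.

At level $j$ a momentum is \emph{slow} if $|k|\le\kappa_{j+1}$. Let $V_j$ be
spanned by the configurations without slow particles for which $|\omega|$ is
odd and $3\le|\omega|\le3n_j$. Let $P_j$ be the orthogonal projection on $V_j$,
and $Q_j$ the one on functions with modes $\le\kappa_j$. The space $V_j$ is
finite-dimensional, and on it we set $R_j=(\nu S-P_jAP_j)^{-1}$. As $A$ is
antisymmetric,
\begin{equation}\label{eq:R}
  \nu\|R_jg\|_1^2=\nu\|R_j^*g\|_1^2=\re\langle g,R_jg\rangle,\qquad
  \|R_jg\|_1\le\nu^{-1}\|g\|_{-1}.
\end{equation}
For slow $k\in h\Z$, including $k=0$, we define
\[
  J_k^j=P_j(1-Q_j)J_k,\qquad \chi_k^j=R_jJ_k^j,\qquad
  D_j(k)=\nu+\langle J_k,\chi_k^j\rangle .
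\]
The complex number $D_j(k)$ is the viscosity generated by the modes above
$\kappa_j$. From~\eqref{eq:Theta} we get
\begin{equation}\label{eq:J}
  \|P_jJ_k\|_{-1}\lesssim j^{3/2},\qquad \|P_jQ_{j-6}J_k\|_{-1}\lesssim j,\qquad
  \|(1-Q_j)J_k-J_k^j\|_{-1}=O(j^{-\infty}).
\end{equation}
Complex conjugation shows that $D_j(-k)=\overline{D_j(k)}$, so $D_j(0)$ is
real. The reflection $k\mapsto-k$ turns $A$ into $-A$. Changing the sign of
$\lambda$ therefore replaces $R_j$ by $R_j^*$ and $D_j(k)$ by
$\overline{D_j(k)}$.

We need to know that $\chi_k^j$ has neither too many particles nor particles
far below $\kappa_j$. A single weight measures both:
\[
  Z(\omega)=\sum_{k\in\omega}z(k),\qquad z(k)=\max\{1,\kappa_j/|k|\}^{1/4}.
\]
In contrast with Lemma~\ref{lem:basic}, the next bound does not depend on the
degree.

\begin{lemma}\label{lem:comm}
Let $A_\Gamma$ be obtained from $P_jAP_j$ by multiplying its matrix elements by
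numbers $\Gamma(\omega',\omega'')$ with
\[
  |\Gamma(\omega',\omega'')|\le\Gamma_0(\omega',\omega''):=
  \frac{|Z(\omega')-Z(\omega'')|}{Z(\omega')\wedge Z(\omega'')} .
\]
Then $|\langle G,A_\Gamma F\rangle|\lesssim j^{3/2}\|F\|_1\|G\|_1$ for all
$F,G\in V_j$.
\end{lemma}

\begin{proof}
A term $a_m^*a_\ell$ of $W_{pq}$ links $\omega''=\omega+\ell$ to
$\omega'=\omega+m$. Both have at least three particles and $p\wedge q\le2$, so
$\omega$ is not empty. Let
$\kappa=(E(\omega)/|\omega|)^{1/2}\in(\kappa_{j+1},1]$. At least half of the
particles of $\omega$ lie in $[-2\kappa,2\kappa]$, whence
$Z(\omega)\gtrsim|\omega|z(\kappa)$. It follows that
\[
  \Gamma_0\le\frac{\sum_az(\ell_a)+\sum_az(m_a)}{Z(\omega)}
  \lesssim\frac{\zeta(\ell)\zeta(m)}{|\omega|},\qquad
  \zeta(\ell)=1+\sum_a(\kappa/|\ell_a|)^{1/4}.
\]
For each $\omega$ we apply~\eqref{eq:CS} with this $\kappa$, and with a factor
$\zeta(\ell)^2$ inserted in the sums which define $\Theta_p$. The singularity
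$|\ell_a|^{-1/2}$ is integrable, so we still have $\Theta_1,\Theta_2\lesssim1$
and $\Theta_3\lesssim\log(e/\kappa)\lesssim j^3$. Because $p+q=4$ we can split
$|\omega|^{-1}=|\omega|^{(1-p)/2}|\omega|^{(1-q)/2}$. It thus suffices to show
\[
  \sum_\omega|\omega|^{1-p}\cE_p(F,\omega)\lesssim\|F\|_1^2 ,
\]
where the sum is over nonempty $\omega$. This follows from~\eqref{eq:count}.
Indeed, if $|\omega'|=n>p$ and $\omega=\omega'-\ell$, then $|\omega|\ge n/4$
and $\kappa^2\le4E(\omega')/n$, so that
$\sum_{\ell\subset\omega'}(\kappa^2+|\ell|^2)\lesssim n^{p-1}E(\omega')$.
\end{proof}

Let $\theta=\min\{1,(2-Z/n_j)_+\}$, viewed as a diagonal operator. The
\emph{corrector} is $\psi_k^j=\theta\chi_k^j$. Its configurations have total
momentum $k$ and between $3$ and $2n_j$ particles, each of modulus at least
$\kappa_j'$.

\begin{lemma}\label{lem:loc}
We have $\nu\|\psi_k^j\|_1\le\nu\|\chi_k^j\|_1\lesssim j^{3/2}$. The norms
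$\|\chi_k^j-\psi_k^j\|_1$ and $\|P_jL\psi_k^j+J_k^j\|_{-1}$ are negligible,
uniformly in $k$.
\end{lemma}

\begin{proof}
Let $\alpha\in(0,1]$ and $F=Z^\alpha\chi_k^j$. Testing the equation for
$\chi_k^j$ with $Z^\alpha F$ and using $\re\langle F,AF\rangle=0$, we find
\[
  \nu\|F\|_1^2=\re\langle F,Z^\alpha J_k^j\rangle+\re\langle F,A_\Gamma F\rangle,
  \qquad\Gamma=\big(Z(\omega')/Z(\omega'')\big)^\alpha-1 .
\]
Here $|\Gamma|\le\alpha\Gamma_0$. By Lemma~\ref{lem:comm} the last term is at
most $\frac\nu2\|F\|_1^2$ if $\alpha=cj^{-3/2}$ with a small $c>0$. Moreover
\[
  \|Z^\alpha J_k^j\|_{-1}^2\lesssim h^2\sum_{\ell_1,\ell_2\in\Lambda}
  \frac{1+(\kappa_j/|\ell_1|)^{1/2}}{\kappa_j^2+\ell_1^2+\ell_2^2}\lesssim j^3,
\]
so $\nu\|F\|_1\lesssim j^{3/2}$. Now $1-\theta\le n_j^{-\alpha}Z^\alpha$ and
$n_j^{-\alpha}=\exp(-cj^{1/4})$. Hence $\|(1-\theta)\chi_k^j\|_1$ and
$\|(1-\theta)J_k^j\|_{-1}$ are negligible. Finally,
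\[
  P_jL\psi_k^j=-\theta J_k^j+A_{\Gamma'}F,\qquad
  \Gamma'=\big(\theta(\omega'')-\theta(\omega')\big)Z(\omega'')^{-\alpha}.
\]
We claim that $|\Gamma'|\le2n_j^{-\alpha/2}\Gamma_0$. If
$Z(\omega'')\ge n_j^{1/2}$, this holds because
$|\theta(\omega'')-\theta(\omega')|\le2\Gamma_0$. Otherwise $\Gamma'\ne0$ forces
$Z(\omega')>n_j$, and then $\Gamma_0\ge n_j^{1/2}/2$. Another application of
Lemma~\ref{lem:comm} ends the proof.
\end{proof}

Thanks to this localization, the corrector equation is not disturbed by the
presence of slow particles. For a polynomial $f$ with modes $\le\kappa_{j+1}$
let
\[
  X_jf=\sum_{k\text{ slow}}\mathrm ik\,\psi_k^j\,a_kf,\qquad
  S_jf=\sum_{k\text{ slow}}D_j(k)k^2a_k^*a_kf .
\]

\begin{lemma}\label{lem:FD}
If $f$ has modes $\le\kappa_{j+1}$ and degree at most $n$, then, with constants
that depend on $n$,
\begin{equation}\label{eq:FD}
  \|L(f+X_jf)+S_jf-Q_jAf\|_{-1}\le O(j^{-\infty})\|f\|_1,\qquad
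  \|X_jf\|_1\lesssim\max_k\|\chi_k^j\|_1\|f\|_1 .
\end{equation}
Moreover $\|L\psi_k^j+J_k^j-\mathrm ik(D_j(k)-\nu)u_k\|_{-1}$ is negligible for
all slow $k$, the last term being absent for $k=0$.
\end{lemma}

\begin{proof}
Let $\delta=\kappa_{j+1}$. Consider $\Psi=\sum_{k\text{ slow}}\psi_k^jg_k$,
where the $g_k$ have modes $\le\delta$ and degree at most $n$, and
$\sum_k\|g_k\|^2\le1$. In each summand the two factors depend on disjoint sets
of variables. Different summands are supported on disjoint sets of
configurations, since the particles that are not slow have total momentum $k$.
Therefore $\|\Psi\|_1\lesssim\max_k\|\chi_k^j\|_1$. We show that, up to an
error which is negligible in $\|\cdot\|_{-1}$,
\begin{equation}\label{eq:dress}
  L\Psi=-\sum_kJ_k^jg_k+\sum_k\mathrm ik(D_j(k)-\nu)a_k^*g_k .
\end{equation}

Write $A=A^0+A^\delta$. The configurations of $A^0\psi_k^j$ have no slow
particle, and their size is odd and at most $2n_j+2$. The size cannot be one,
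because the total momentum is slow. On the other hand, each term of $A^\delta$
either kills $\psi_k^j$ or creates a slow particle. Thus
$A^0\psi_k^j=P_jA\psi_k^j$, and
\[
  L\Psi=\sum_k(P_jL\psi_k^j)g_k-\nu\sum_k\psi_k^jSg_k+A^\delta\Psi .
\]
By Lemma~\ref{lem:loc} the first sum gives the first term of~\eqref{eq:dress}.
The second one has norm $\lesssim j^{3/2}(\delta/\kappa_j')^2$.

In $A^\delta\Psi$, the part supported on configurations with a particle of
modulus at least $\kappa_j'$ is negligible, by Lemma~\ref{lem:basic}~ii) with
$\kappa=\kappa_j'$. In the remaining part all particles of $\psi_k^j$ have been
annihilated. There must then be exactly three of them, and $W_{31}$ has merged
them into one particle of momentum $k$. This part equals
$\sum_k\mathrm ik\langle J_k,\psi_k^j\rangle a_k^*g_k$. Here we may replace
$\psi_k^j$ by $\chi_k^j$, using Lemma~\ref{lem:loc}, \eqref{eq:J} and the bound
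$\|\sum_kkc_ka_k^*g_k\|_{-1}\le\max_k|c_k|$. This proves~\eqref{eq:dress}.

Taking a single $g_k$ equal to $1$ gives the last assertion.
For~\eqref{eq:FD} take $\|f\|_1=1$ and $g_k=\mathrm ika_kf$. It remains to check
that $(1-Q_j)Af-\sum_k\mathrm ikJ_k^ja_kf$ is negligible. The operator $W_{31}$
does not contribute to $(1-Q_j)Af$. What is left of $W_{13}$ creates triples
with one slow entry and one entry above $\kappa_j$ in modulus. The operator
$W_{22}$ creates pairs with $|[m]|\le2\delta$ and $|m|>\kappa_j$. In both cases
$\Theta_q\lesssim\delta/\kappa_j$ with $\kappa=0$, and~\eqref{eq:CS} applies.
\end{proof}

\subsection{The effective viscosity}

The correctors of the previous levels allow us to compute $R_j$ on the low
frequency part of the current.

\begin{lemma}\label{lem:step}
Let $\beta>0$ and assume that $\re D_i\ge\beta j^{3/2}$ for
$j-6\le i\le j-2$. Let $|k|\le\kappa_{j+1}$. Let $g$ and $g'$ be restrictions
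of $P_jJ_k$ to two sets of configurations, where $g$ has modes
$\le\kappa_{j-1}$. Then, with constants that depend on $\beta$,
\begin{equation}\label{eq:step}
  \langle g',R_jg\rangle=\langle g',S_{j-2}^{-1}g\rangle+O(1).
\end{equation}
Furthermore, if $\mathcal T_j(k)$ is the set of $\ell\in\Lambda^3$ with
$[\ell]=k$, $\kappa_j<\max_a|\ell_a|\le\kappa_{j-1}$ and
$\min_a|\ell_a|>\kappa_{j+1}$, then
\begin{equation}\label{eq:rec}
  D_j(k)=D_{j-1}(k)+6\gamma^2h^2\sum_{\ell\in\mathcal T_j(k)}
  \frac1{\sum_aD_{j-2}(\ell_a)\ell_a^2}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $g_0=g$, and for $r=0,\dots,4$ let
\[
  f_r=S_{j-2-r}^{-1}g_r,\qquad g_{r+1}=P_jQ_{j-2-r}Af_r .
\]
These are elements of $V_j$ of bounded degree, and $f_r$ is well defined since
$g_r$ has modes $\le\kappa_{j-1-r}$. The assumption gives
$\|f_r\|_1\lesssim j^{-3/2}\|g_r\|_{-1}$. Since
$\log(\kappa_{j-6}/\kappa_{j+1})\lesssim j^2$, Lemma~\ref{lem:basic}~i) gives
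$\|g_{r+1}\|_{-1}\lesssim j\|f_r\|_1$. Together with~\eqref{eq:J} we obtain
\[
  \|g_r\|_{-1}\lesssim j^{1-r/2},\qquad\|f_r\|_1\lesssim j^{-(1+r)/2}.
\]
The function $F=\sum_{r=0}^4(f_r+X_{j-2-r}f_r)$ lies in $V_j$.
By~\eqref{eq:FD} it satisfies $-P_jLF=g_0-g_5$ up to a negligible error. Hence
$\|R_jg-F\|_1\lesssim j^{-3/2}$, and
$\langle g',R_jg\rangle=\langle g',F\rangle+O(1)$. The terms $X_{j-2-r}f_r$
have at least five particles and are orthogonal to $g'$. For $r\ge1$ we have
$|\langle g',f_r\rangle|\le\|Q_{j-6}g'\|_{-1}\|f_r\|_1\lesssim1$. This
proves~\eqref{eq:step}.

Now take $g=P_j(Q_{j-1}-Q_j)J_k$. Up to negligible errors we have
$J_k^j=J_k^{j-1}+g$ by~\eqref{eq:J}, and $-P_jL\psi_k^{j-1}=J_k^{j-1}$ by
Lemma~\ref{lem:FD}. As $\psi_k^{j-1}\in V_j$, the norm
$\|\chi_k^j-\chi_k^{j-1}-R_jg\|_1$ is negligible. Pairing with $g'=P_jJ_k$ and
using~\eqref{eq:step} gives~\eqref{eq:rec}.
\end{proof}

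We have no continuity of $D_j(k)$ in $k$ to start from. The recursion makes up
for this, because it contracts the oscillation in $k$.

\begin{lemma}\label{lem:stable}
For every $\beta\in(0,1)$ there is $j_0=j_0(\beta,\lambda,\nu_0)$ with the
following property. Suppose that for some $j_1\ge j_0$
\begin{equation}\label{eq:init}
  \re D_i\ge\beta i^{3/2},\qquad|D_i|\le\beta^{-1}i^{3/2},\qquad
  j_1-7\le i\le j_1 .
\end{equation}
Then $j^{-3/2}D_j(k)\to c_*$ as $j\to\infty$, uniformly in
$h,|k|\le\kappa_{j+1}$.
\end{lemma}

\begin{proof}
For $w,w'$ in the right half-plane let
$\mathfrak d(w,w')=|w-w'|/(\re w\,\re w')^{1/2}$. A direct computation and the
Cauchy--Schwarz inequality show that
\begin{equation}\label{eq:hyp}
  \mathfrak d(1/w,1/w')=\mathfrak d(w,w'),\qquad
  \mathfrak d\Big(\sum_aw_a,\sum_aw_a'\Big)\le\max_a\mathfrak d(w_a,w_a').
\end{equation}
Let $d_i=D_i(0)$, $\Delta_i=\max_{k,k'}\mathfrak d(D_i(k),D_i(k'))$ and
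$\Delta_*=2\beta^{-2}$. As long as $\Delta_i\le\Delta_*$, the numbers
$\re D_i(k)$, $|D_i(k)|$ and $d_i$ are comparable, with constants that depend
only on $\beta$. We prove by induction on $i\ge j_1-7$ that $\re D_i>0$ and
\begin{equation}\label{eq:ind}
  \beta'i^{3/2}\le d_i\le i^{3/2}/\beta',\qquad
  \Delta_i\le\bar\Delta_i:=\Delta_*\min\{1,(j_1/i)^\sigma\}.
\end{equation}
The constants $\beta'\le\beta$, $\sigma\le1/4$ and $j_0$ are chosen below, in
this order. For $i\le j_1$ the claim follows from~\eqref{eq:init}. Let $j>j_1$
and assume it for $i<j$.

We first write the sum in~\eqref{eq:rec} over a set that does not depend on
$k$. Let $\mathcal T$ consist of the triples with $[\ell]=0$,
$2\kappa_j<\max_a|\ell_a|\le\kappa_{j-1}/2$ and
$\min_a|\ell_a|>2\kappa_{j+1}$. Adding $k$ to $\ell_3$ maps $\mathcal T$ into
$\mathcal T_j(k)$. This changes $\ell_3^2$ by a negligible fraction of
$|\ell|^2$, and the triples which are missed satisfy
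$h^2\sum|\ell|^{-2}=O(1)$. Therefore $D_j(k)=D_{j-1}(k)+H(k)+O(1)$ with
\[
  H(k)=6\gamma^2h^2\sum_{\ell\in\mathcal T}
  \frac1{D_{j-2}(\ell_1)\ell_1^2+D_{j-2}(\ell_2)\ell_2^2
  +D_{j-2}(\ell_3+k)\ell_3^2}.
\]
The quadratic form $\ell_1^2+\ell_2^2+(\ell_1+\ell_2)^2$ has determinant $3$,
so integration in polar coordinates gives
\begin{equation}\label{eq:mass}
  h^2\sum_{\ell\in\mathcal T}|\ell|^{-2}
  =\frac{2\pi}{\sqrt3}\log\frac{\kappa_{j-1}}{\kappa_j}+O(1)
  =2\sqrt3\,\pi j^2+O(j).
\end{equation}
Thus $\re H(k)$ and $|H(k)|$ lie between $C_1^{-1}j^2/d_{j-2}$ and
$C_1j^2/d_{j-2}$, where $C_1=C_1(\beta,\lambda)$. In particular $\re D_j>0$ and
$0\le d_j-d_{j-1}=O(j^{1/2})$ if $j_0$ is large. In the same way
$d_{j-1}-d_{j-2}=O(j^{1/2})$.

The lower bound on $d_j$ is clear if $d_{j-1}\ge\beta'j^{3/2}$. Otherwise
$d_j-d_{j-1}\ge j^{1/2}/(2C_1\beta')$, which exceeds
$\beta'(j^{3/2}-(j-1)^{3/2})$ for small $\beta'$. The upper bound is clear if
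$d_{j-1}\le j^{3/2}/(2\beta')$. Otherwise $d_j-d_{j-1}\le4C_1\beta'j^{1/2}$,
which is less than $(j^{3/2}-(j-1)^{3/2})/\beta'$ for small $\beta'$.

To bound $\Delta_j$, observe that the denominators in $H(k)$ and $H(k')$ have
their first two terms in common. Since $\ell_1^2+\ell_2^2\ge\ell_3^2/2$, these
terms carry at least a fixed fraction of the real part. By~\eqref{eq:hyp} we get
$\mathfrak d(H(k),H(k'))\le q\Delta_{j-2}$ with $q=q(\beta)<1$. Write
$x=\re D_{j-1}(k)$ and $y=\re H(k)$, and let $x',y'$ be the same quantities for
$k'$. Then
\begin{align*}
  |D_j(k)-D_j(k')|&\le\bar\Delta_{j-2}\big(\sqrt{xx'}+q\sqrt{yy'}\big)+O(1)\\
  &\le\bar\Delta_{j-2}\big(\sqrt{(x+y)(x'+y')}-(1-q)\sqrt{yy'}\big)+O(1).
\end{align*}
Here $x,x'$ are of order $j^{3/2}$ and $y,y'$ are of order $j^{1/2}$. Hence
$\Delta_j\le\bar\Delta_{j-2}(1-c/j)+O(j^{-3/2})$, with $c>0$ independent of
$\sigma$. We have $\bar\Delta_{j-2}\le\bar\Delta_j(1+3\sigma/j)$ and
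$\bar\Delta_j\ge j^{-1/4}$, so $\Delta_j\le\bar\Delta_j$ if $\sigma\le c/6$ and
$j_0$ is large. This closes the induction.

Since $\Delta_j\to0$, \eqref{eq:mass} now gives
$H(0)=12\sqrt3\,\pi\gamma^2j^2(1+o(1))/d_{j-2}$. Therefore
$d_j^2-d_{j-1}^2=3c_*^2j^2(1+o(1))$, because $8\sqrt3\,\pi\gamma^2=c_*^2$. The
claim follows by summation.
\end{proof}

\begin{proposition}\label{prop:D}
For every $\nu>0$ we have $j^{-3/2}D_j(k)\to c_*$ and
$j^{-3/2}\nu\|\chi_k^j\|_1^2\to c_*$ as $j\to\infty$, uniformly in
$h,|k|\le\kappa_{j+1}$.
\end{proposition}

\begin{proof}
Let $g=J_k^j$ and $g'=P_jQ_jJ_k$, so that
$D_j(k)=\nu+\langle g+g',R_jg\rangle$. Suppose that the first limit holds for
some value of $\nu$. We apply~\eqref{eq:step} for $-\lambda$, with $g'$ as the
source. Since $g$ and $g'$ have disjoint supports, we get
\begin{equation}\label{eq:cross}
  \langle g',R_jg\rangle=O(1),\qquad\langle g',R_jg'\rangle=O(j^{1/2}),\qquad
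  \langle g,R_jg\rangle=D_j(k)-\nu+O(1).
\end{equation}
By~\eqref{eq:R}, the second limit then holds as well.

Next we prove the first limit for one large viscosity. By~\eqref{eq:R}
and~\eqref{eq:J} we have $|D_i-\nu|\le C_2^2i^3/(2\nu)$, for some $C_2\ge1$ that
depends only on $\lambda$. Take $\nu_0=1$, $\beta=1/(2C_2)$, a large
$j_1\ge j_0(\beta,\lambda,1)$ and $\nu_1=C_2j_1^{3/2}$. For $\nu=\nu_1$ we have
$|D_i-\nu_1|\le\nu_1/2$ for $i\le j_1$. So~\eqref{eq:init} holds and
Lemma~\ref{lem:stable} applies.

Now let $\nu>0$ be arbitrary, and allow constants to depend on $\nu$ and
$\nu_1$. Write $R$ and $R'$ for the operator $R_j$ at the viscosities $\nu$ and
$\nu_1$. Then
\[
  R-R'=(\nu_1-\nu)RSR'=(\nu_1-\nu)R'SR .
\]
By~\eqref{eq:R} the norms $\|Rg\|_1$ and $\|R'g\|_1$ are thus comparable.
By~\eqref{eq:cross} for $\nu_1$, the norm $\|R'g\|_1=\|R'^*g\|_1$ is of order
$j^{3/4}$, and $\|R'^*g'\|_1\lesssim j^{1/4}$. It follows that
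$\re\langle g,Rg\rangle\gtrsim j^{3/2}$ and
\begin{align*}
  |\langle g,Rg\rangle|&\lesssim|\langle g,R'g\rangle|+\|R'^*g\|_1\|Rg\|_1
  \lesssim j^{3/2},\\
  |\langle g',Rg\rangle|&\lesssim|\langle g',R'g\rangle|+\|R'^*g'\|_1\|Rg\|_1
  \lesssim j .
\end{align*}
So~\eqref{eq:init} holds at the viscosity $\nu$, for some $\beta$ and all large
$j_1$. We conclude by Lemma~\ref{lem:stable}.
\end{proof}

\subsection{Regularization by the effective noise}

From now on $h\le\eps$ and $b_\eps$ is bounded. Macroscopic times lie in a
fixed bounded interval, on which constants may depend. We choose $j$ such that
$\kappa_{j+3}<\eps\le\kappa_{j+2}$. Then $D_\eps\sim c_*j^{3/2}$, and both
$D_j(k)$ and $D_{j-1}(k)$ equal $D_\eps(1+o(1))$. In macroscopic units we write
\[
  U_t=u_{\tau t},\qquad\sS=\eps^{-2}S,\qquad\sB=\tau\rho B,\qquad
  |F|_\pm=\|(1+\sS)^{\pm1/2}F\|=\eps^{\mp1}\|F\|_{\pm1,\eps}.
\]
The symmetric part of the generator $\tau\cL$ of $U$ is $-\nu\sS/D_\eps$. The
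It\^o trick of~\cite{GJ13,GP16} therefore reads
\begin{equation}\label{eq:bare}
  \E\Big[\sup_{t\le T}\Big|\int_0^tG(U_s)\dd s\Big|^p\Big]
  \lesssim(TD_\eps)^{p/2}|G|_-^p .
\end{equation}
It holds for all polynomials if $p=2$, and for those of bounded degree if
$p=4$. Indeed, write $G=w+\sS w$. The integral of $\sS w$ is $D_\eps/(2\nu)$
times the sum of a forward and a backward Dynkin martingale increment of $w$.
These are bounded by the Burkholder--Davis--Gundy inequality and, for $p=4$,
hypercontractivity. The integral of $w$ is bounded by stationarity.

Our aim is to remove the factor $D_\eps$. We call a polynomial
\emph{macroscopic} if it has modes $\le\eps j^4$ and its degree is bounded
independently of $\eps$.

\begin{lemma}\label{lem:macro}
For every macroscopic $f$ there is a polynomial $\tilde f=f+f'+f''$, with $f'$
of bounded degree, such that
\[
  \tau\cL\tilde f=-\tau S_jf+\sB f+f'+r
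\]
and
\[
  |f'|_+\lesssim j^{-1/2}|f|_+,\qquad\|f''\|\le O(j^{-\infty})|f|_+,\qquad
  |r|_-\lesssim j^{-1}|f|_+,\qquad\tau\|\tilde f\|_1^2\lesssim|f|_+^2 .
\]
\end{lemma}

\begin{proof}
Let $|f|_+=1$ and set
\[
  f'=(\tau^{-1}+S_{j-1})^{-1}Q_jAf,\qquad f''=X_jf+X_{j-1}f' .
\]
By~\eqref{eq:FD} at the levels $j$ and $j-1$, the identity holds with
$r=\tau Q_{j-1}Af'+\sB f'+\sB f''$, up to an error that is negligible in
$|\cdot|_-$. Since $\log(\kappa_{j-1}/\eps)\lesssim j^2$,
Lemma~\ref{lem:basic}~i) gives $|f'|_+\lesssim j/D_\eps\lesssim j^{-1/2}$, and
then $|\tau Q_{j-1}Af'|_-\lesssim j^{-1}$. By~\eqref{eq:FD} and
Proposition~\ref{prop:D} we have $\|f''\|_1^2\lesssim\eps^2D_\eps$. This gives
the bound on $\|\tilde f\|_1$. It also gives the bound on $\|f''\|$, because
$E\ge\kappa_j'^2$ on the support of $f''$.

It remains to estimate $\sB f'$ and $\sB f''$. As
$\tau|\rho|\lesssim\eps^{-3/2}$, Lemma~\ref{lem:basic}~iii) shows that
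\[
  |\sB F|_-\lesssim n^2(\eps/\kappa)^{1/2}|F|_+
\]
for $F$ of degree at most $n$, provided that either $\kappa=\eps$ or
$E\ge\kappa^2$ on the support of $F$. With $\kappa=\kappa_j'$ we see that
$\sB f''$ is negligible. Let $f'_0$ be the projection of $f'$ on functions with
modes $\le\eps j^4$. With $\kappa=\eps j^4$ we get
$|\sB(f'-f_0')|_-\lesssim j^{-5/2}$. With $\kappa=\eps$ and
Lemma~\ref{lem:basic}~i) we get
$|\sB f_0'|_-\lesssim|f_0'|_+\lesssim(\log j)^{1/2}/D_\eps\lesssim j^{-1}$.
\end{proof}

Let $\mathcal G$ be the grid of multiples of $j^{-4}$ in our time interval.
Hypercontractivity with exponent $16$ for $f'$, and a union bound for $f''$,
show that
\begin{equation}\label{eq:grid}
  \E\Big[\max_{t\in\mathcal G}|(\tilde f-f)(U_t)|^2\Big]\lesssim j^{-1/2}|f|_+^2 .
\end{equation}

\begin{proposition}[Effective It\^o trick]\label{prop:ito}
For every macroscopic $G$,
\[
  \E\Big[\sup_{t\le T}\Big|\int_0^tG(U_s)\dd s\Big|^2\Big]
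  \lesssim(T+j^{-1/2})|G|_-^2 .
\]
\end{proposition}

\begin{proof}
Let $|G|_-=1$ and $f=(2+\tau S_j+\tau S_j^*)^{-1}G$. Then $f$ is macroscopic
and $|f|_+\lesssim1$. We apply Lemma~\ref{lem:macro} to $f$ twice, for
$\lambda$ and for $-\lambda$, and mark the results with the indices $1$ and
$2$. The terms $\pm\sB f$ cancel, so
\[
  \tau\cL\tilde f_1+\tau\hat\cL\tilde f_2=-G+2f+f_1'+f_2'+r_1+r_2 .
\]
Let $\cM$ be the Dynkin martingale of $\tilde f_1$ along $U$, and $\hat\cM$
that of $\tilde f_2$ along $U_{T-\cdot}$. Then
\begin{align*}
  \int_0^tG(U_s)\dd s={}&\cM_t+\hat\cM_T-\hat\cM_{T-t}
  +(\tilde f_2-\tilde f_1)(U_t)-(\tilde f_2-\tilde f_1)(U_0)\\
  &+\int_0^t(2f+f_1'+f_2'+r_1+r_2)(U_s)\dd s .
\end{align*}
We take the maximum of the square over $t\in\mathcal G\cap[0,T]$, and then the
expectation. The martingales contribute $O(T)$ by Doob's inequality. The
boundary terms contribute $O(j^{-1/2})$ by~\eqref{eq:grid}. The last integral
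contributes $O(T^2+TD_\eps j^{-2})$ by~\eqref{eq:bare}. Finally,
by~\eqref{eq:bare} with $p=4$, the largest oscillation of $\int G(U_s)\dd s$
over a cell of the grid has fourth moment
$\lesssim j^4(j^{-4}D_\eps)^2\lesssim j^{-1}$.
\end{proof}

Fix a real $\varphi\in\cS(\R)$, on which constants may now depend. Let $Y$ be
the linear polynomial with $Y(U_t)=\int u_t^\eps\varphi$, that is
\[
  Y=\Big(\frac h{2\pi\eps}\Big)^{1/2}\sum_{k\in\Lambda}\hat\varphi(-k/\eps)u_k,
  \qquad\hat\varphi(p)=\int e^{-\mathrm ipx}\varphi(x)\dd x .
\]
Let $y$ be the part of this sum with $|k|\le\eps j^4$. Then $y$ is macroscopic
and $|Y-y|_+$ is negligible. Choose $\vartheta\in\cS(\R)$ such that
$\hat\vartheta$ is even, takes values in $[0,1]$, equals $1$ on $[-1,1]$ and
vanishes outside $[-2,2]$. Put $\vartheta^M=M\vartheta(M\cdot)$, and define the
polynomial $N^M$ by
\[
  N^M(U_t)=-b_\eps\int(\vartheta^M*u_t^\eps)^2\varphi' .
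\]

\begin{proposition}[Boltzmann--Gibbs principle]\label{prop:BG}
For $q\in\{0,1,2,3\}$ and $M\ge1$,
\[
  \limsup_{\eps\to0}\E\Big[\sup_{t\le T}\Big|\int_0^t
  \big(y^q(\sB y-N^M)\big)(U_s)\dd s\Big|^2\Big]\lesssim\frac TM .
\]
\end{proposition}

\begin{proof}
For $M\le M':=j^4/4$, the polynomial $N^M$ is macroscopic. It is obtained from
the second chaos element $\sB y$ by multiplying its kernel by
$\hat\vartheta(\ell_1/\eps M)\hat\vartheta(\ell_2/\eps M)$.
By~\eqref{eq:AB}, with a sum over $p_1,p_2\in\eps^{-1}\Lambda$,
\[
  |\sB y-N^M|_-^2\lesssim\frac{h^2}{\eps^2}\sum_{|p_1|\vee|p_2|>M}
  \frac{|\widehat{\varphi'}(p_1+p_2)|^2}{1+p_1^2+p_2^2}\lesssim\frac1M ,
\]
and in the same way $\|N^M\|^2\lesssim M$. By the Leibniz rule and
hypercontractivity, multiplication by $y$ is bounded for $|\cdot|_+$ on
polynomials of bounded degree. By duality the same is true for $|\cdot|_-$. We
apply~\eqref{eq:bare} to $y^q(\sB y-N^{M'})$, which gives
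$O(D_\eps/M')=o(1)$, and Proposition~\ref{prop:ito} to $y^q(N^{M'}-N^M)$.
\end{proof}

The corrector at $k=0$ gives the asymptotics of the diffusivity.

\begin{proof}[Proof of Theorem~\ref{thm:GK}]
Choose $\eps$ such that $\tau=t$. Then $\log(1/\eps)\sim\frac12\log t$, and
$h\le\eps$ for large $t$. Let
\[
  f=(\tau^{-1}+S_{j-1})^{-1}Q_jJ_0,\qquad F=\psi_0^j+f+X_{j-1}f .
\]
Since $\|Q_jJ_0\|_{-1,\eps}\lesssim j$, we have
$\|f\|_{1,\eps}\lesssim j^{-1/2}$. By~\eqref{eq:J} and
Lemmas~\ref{lem:basic} and~\ref{lem:FD},
\[
  LF=-J_0+\tau^{-1}f+r,\qquad\|r\|_{-1,\eps}\lesssim j^{1/2}.
\]
Both $\eps\|f\|$ and $\eps\|F\|$ tend to $0$. By~\eqref{eq:bare}, the second
moment of $\eps\int_0^\tau r(u_s)\dd s$ is $O(j/D_\eps)=o(1)$. Thus
$\int_0^\tau J_0(u_s)\dd s$ equals the Dynkin martingale of $F$, up to
$o(1/\eps)$ in $L^2$. We have $\|F-\chi_0^j\|_1\lesssim j^{1/4}$, so by
Proposition~\ref{prop:D} this martingale has variance
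$2\nu\tau\|F\|_1^2\sim2\tau D_\eps=2\eps^{-2}$. Hence
$\mathcal D(t)\sim D_\eps\sim c_*(\frac12\log t)^{1/2}$.
\end{proof}

\section{The invariance principle}

We turn to Theorem~\ref{thm:main}. The correctors have very high degree, and we
control only their second moments. For this reason we obtain both the
continuity and the bracket of the limiting martingale from the behavior of $y$
over short times.

\paragraph{Short times}
Write $y_t=y(U_t)$ and
\[
  \cA_t^\eps(\varphi)=\int_0^t\sB y(U_s)\dd s,\quad
  I_t=\cA^\eps_t(\varphi)-\int_0^t\sS y(U_s)\dd s,\quad
  I_t^M=\int_0^t(N^M-\sS y)(U_s)\dd s .
\]
We apply Lemma~\ref{lem:macro} to $f=y^q$, $1\le q\le4$. Since $\|\sS f\|$ is
bounded, Proposition~\ref{prop:D} gives $\|(\tau S_j-\sS)f\|\to0$. With
$\sigma_\eps^2=\langle y,\sS y\rangle\to\|\varphi'\|_{L^2}^2$, the chain rule
yields
\begin{equation}\label{eq:mart}
  y_t^q-y_0^q=q\int_0^ty_s^{q-1}\dd I_s+q(q-1)\sigma_\eps^2\int_0^ty_s^{q-2}\dd s
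  +\cM_t^{(q)}+o(1).
\end{equation}
Here $\cM^{(q)}$ is a continuous martingale with stationary increments and
variance $O(t)$. The error tends to $0$ in $L^2$ for each $t$, and
by~\eqref{eq:bare} and~\eqref{eq:grid} so does its maximum over $\mathcal G$.

For $t\le1$ we have, uniformly in $M$,
\begin{equation}\label{eq:incr}
  \limsup_{\eps\to0}\big(\|I_t\|_{L^2}+\|I_t^M\|_{L^2}\big)\lesssim t^{3/4},
  \qquad\limsup_{\eps\to0}\|y_t-y_0\|_{L^2}\lesssim t^{1/2}.
\end{equation}
Indeed, for $M\le t^{-1/2}$ we use $\|N^M\|^2\lesssim M$. For larger $M$, and
for $I$, we compare with $M=t^{-1/2}$ by Proposition~\ref{prop:BG}. The second
bound then follows from~\eqref{eq:mart} with $q=1$.

\begin{lemma}\label{lem:short}
For $t\le1$,
\[
  \limsup_{\eps\to0}\Big(\E\big|\E[(y_t-y_0)^2\mid U_0]-2t\|\varphi'\|_{L^2}^2\big|
  +\E[(y_t-y_0)^4]\Big)\lesssim t^{9/8}.
\]
\end{lemma}

\begin{proof}
All bounds in this proof are meant after taking $\limsup_{\eps\to0}$. Let
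$q\in\{2,4\}$ and $K_s=(y_s-y_0)^{q-1}$. We expand $(y_t-y_0)^q$ in powers of
$y_t$ and use~\eqref{eq:mart} and Proposition~\ref{prop:BG}. Up to an error
$O(M^{-1/2})$ in $L^1$, this gives
\[
  \E[(y_t-y_0)^q\mid U_0]=\E\Big[q\int_0^tK_s\dd I_s^M
  +q(q-1)\sigma_\eps^2\int_0^t(y_s-y_0)^{q-2}\dd s\Bigm|U_0\Big].
\]
The last term equals $2t\sigma_\eps^2$ if $q=2$, and is $O(t^2)$ in $L^1$ if
$q=4$.

We bound the first integral by Young's argument. The variables $y_s$ are
Gaussian with bounded variance, so H\"older's inequality and~\eqref{eq:incr}
give $\|K_{s'}-K_s\|_{L^2}\lesssim|s'-s|^{3/8}$. Let $\Sigma_n$ be the left
point Riemann sum for the partition of $[0,t]$ into $2^n$ equal parts. Then
$\Sigma_0=0$. The difference $\Sigma_{n+1}-\Sigma_n$ is a sum of $2^n$ products
of an increment of $K$ and an increment of $I^M$. Its $L^1$ norm is therefore
$\lesssim2^n(2^{-n}t)^{9/8}$, uniformly in $M$. For fixed $M$, the sum
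$\Sigma_n$ differs from the integral by $O(M^{1/2}2^{-3n/8})$ in $L^1$. We let
$n\to\infty$ and then $M\to\infty$.
\end{proof}

\paragraph{Tightness}
The treatment of the martingale below follows an idea of Aldous~\cite{Ald}.

\begin{lemma}\label{lem:tight}
The pair $(u^\eps,\cA^\eps)$ is tight in $C(\R_+,\cS'(\R))^2$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By Mitoma's criterion~\cite{Mit} it suffices to consider one test function
$\varphi$ and a bounded time interval. For fixed $M$, the integrals of
$N^M(U_s)$ and of $\sS y(U_s)$ are tight, since the integrands are bounded in
$L^2$. By Proposition~\ref{prop:BG}, so are $\cA^\eps(\varphi)$ and $I$.

Let $a>0$ and $t\le1$. From~\eqref{eq:mart} with $q=1$, \eqref{eq:incr} and
Lemma~\ref{lem:short} we get
\[
  \limsup_{\eps\to0}\E\big[(|\cM_t^{(1)}|-a)_+\big]
  \lesssim a^{-3}t^{9/8}+a^{-1}t^{3/2}.
\]
Doob's inequality for the submartingale $(|\cM^{(1)}|-a)_+$ then shows that
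\[
  \limsup_{\eps\to0}\mathbb P\Big(\sup_{s\le t}|\cM_s^{(1)}|>2a\Big)=o(t),
  \qquad t\to0 .
\]
Since its increments are stationary, $\cM^{(1)}$ is tight.

So on the grid $\mathcal G$, the process $Y(U_t)$ is uniformly close to the
tight process $y_0+I+\cM^{(1)}$. By Lemma~\ref{lem:basic} we have
$|\tau\cL Y|_-\lesssim1$. Dynkin's formula and~\eqref{eq:bare} with $p=4$ show
that the largest oscillation of $Y(U_t)$ over a cell of the grid has fourth
moment $O(j^{-1})$. Hence $Y(U_\cdot)$ is tight.
\end{proof}

\paragraph{Convergence}
We use the following formulation of~\eqref{eq:SBE}, taken
from~\cite[Section~2.1]{GP18}.

\begin{definition}
A process $u$ is a stationary energy solution of~\eqref{eq:SBE} if there is a
process $\cA$ with $\cA_0=0$ such that both have paths in $C(\R_+,\cS'(\R))$
and, for all $\varphi\in\cS(\R)$:
\begin{itemize}
\item[i)] $u_t$ is a standard white noise for every $t$;
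\item[ii)] $\cA(\varphi)$ has zero quadratic variation, and
\[
  \cM_t(\varphi)=u_t(\varphi)-u_0(\varphi)-\int_0^tu_s(\varphi'')\dd s
  -\cA_t(\varphi)
\]
is a martingale in the filtration of $(u,\cA)$, with bracket
$2t\|\varphi'\|_{L^2}^2$;
\item[iii)] for every $T$, the pair $(u_{T-t},\cA_{T-t}-\cA_T)_{t\le T}$
satisfies ii) in its own filtration;
\item[iv)] $\cA_t(\varphi)=-b\lim_{M\to\infty}\int_0^t\int(\vartheta^M*u_s)^2
\varphi'\,\dd x\,\dd s$ in probability, for every $t$.
\end{itemize}
\end{definition}

By~\cite[Theorem~2.4]{GP18}, any two stationary energy solutions have the same
law. In view of Lemma~\ref{lem:tight}, the next result completes the proof of
Theorem~\ref{thm:main}.

\begin{theorem}
Every limit point $(u,\cA)$ of $(u^\eps,\cA^\eps)$ satisfies i)--iv).
\end{theorem}

\begin{proof}
The variable $Y$ is Gaussian, and its variance tends to $\|\varphi\|_{L^2}^2$
because $h/\eps\to0$. This gives i). Property iv) follows from
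Proposition~\ref{prop:BG} with $q=0$ and Fatou's lemma.

By~\eqref{eq:incr} and stationarity we have
$\E|\cA_t(\varphi)-\cA_s(\varphi)|^2\lesssim|t-s|^{3/2}$ for $|t-s|\le1$, so
$\cA(\varphi)$ has zero quadratic variation. The pair $(u^\eps,\cA^\eps)$ is
adapted to the filtration of $U$, and the martingales $\cM^{(1)}$ are bounded in
$L^2$. Passing to the limit in~\eqref{eq:mart}, we see that $\cM(\varphi)$ is a
continuous square integrable martingale in the filtration $(\mathcal F_t)$ of
$(u,\cA)$.

To find its bracket, we combine Lemma~\ref{lem:short} with the Markov property
of $U$ and test against bounded continuous functionals of the past. In the
limit we obtain, for $0\le t-s\le1$,
\[
  \E\Big|\E\big[(u_t(\varphi)-u_s(\varphi))^2\bigm|\mathcal F_s\big]
  -2(t-s)\|\varphi'\|_{L^2}^2\Big|\lesssim(t-s)^{9/8}.
\]
By~\eqref{eq:incr}, replacing $u(\varphi)$ by $\cM(\varphi)$ changes the left
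hand side by $O((t-s)^{5/4})$. Summing over partitions with vanishing mesh, we
find that $\cM_t(\varphi)^2-2t\|\varphi'\|_{L^2}^2$ is a martingale. This
proves ii).

Finally, $U_{T-\cdot}$ is the same model with $-\lambda$ in place of $\lambda$.
This leaves $D_\eps$ unchanged and turns $\cA_t^\eps$ into
$\cA^\eps_{T-t}-\cA^\eps_T$. The argument for ii) therefore also gives iii).
\end{proof}

\end{document}
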